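\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[thm]{Standing Assumptions}
\numberwithin{equation}{section}

\newcommand{\G}{\Gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb F_2}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cE}{\mathcal E}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\In}{In}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\area}{area}

\title{The quasi-isometry classification of generic hyperbolic right-angled Coxeter groups}
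\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A typical $2$-dimensional hyperbolic right-angled Coxeter group has trivial JSJ tree and Menger curve boundary, so neither invariant helps to classify it. We treat the groups defined by regular expanders of large girth, a class which contains almost every $d$-regular graph of large girth for each $d\ge5$. Our main result is that every quasi-isometry between two such groups is at bounded distance from an isomorphism of their Davis complexes. Hence the defining graph is a complete quasi-isometry invariant, and any finitely generated group quasi-isometric to one of these groups is commensurable to it. We also prove that their boundaries have the combinatorial Loewner property, and we find their conformal dimension asymptotically.
\end{abstract}

\maketitle

\section{Introduction}

This paper classifies a generic class of hyperbolic right-angled Coxeter groups up to quasi-isometry, and finds all the quasi-isometries between them. We state the results, sketch the proof, and then compare with earlier work.

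Let $\G$ be a finite simplicial graph. The \emph{right-angled Coxeter group} $W_\G$ is generated by one involution for each vertex of $\G$, subject to the relations that adjacent vertices commute. If $\G$ has girth at least $5$, then $W_\G$ is hyperbolic and acts geometrically on a CAT(0) square complex $\Sigma_\G$, its \emph{Davis complex}.

Dani and Thomas \cite{DT} began the quasi-isometry classification of these groups. They read Bowditch's JSJ tree from $\G$, and showed that it is a complete invariant when $\G$ contains no subdivided $K_4$. Their method needs a pair of vertices which separates $\G$. Most graphs have no such pair. The JSJ tree is then a point, and the boundary is usually the Menger curve. We work in this situation.

Fix $d\ge5$ and $\eps>0$. For a set $S$ of vertices, let $\partial S$ be the set of edges with exactly one endpoint in $S$.

\begin{assumption}\label{SA}
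The graph $\G$ has $n$ vertices, and:
\begin{enumerate}
\item it is $d$-regular;
\item $|\partial S|\ge\eps|S|$ whenever $|S|\le n/2$;
\item $|\partial S|>2|S|$ whenever $0<|S|\le\eps n$; and
\item its girth is at least $g$, where $g=g(d,\eps)$ is sufficiently large.
\end{enumerate}
\end{assumption}

Conditions (2) and (3) hold with $\eps=1/2$ if the Cheeger constant of $\G$ exceeds $2$. So the Ramanujan graphs of \cite{LPS} with valence at least $11$ and enough vertices are examples. For a suitable $\eps=\eps(d)$, conditions (2) and (3) also hold for almost every $d$-regular graph. Our main result is the following.

\begin{thm}\label{thm:main}
Let $\G$ and $\G'$ satisfy Standing Assumptions~\ref{SA}. Every quasi-isometry $W_{\G'}\to W_\G$ is at bounded distance from a unique isomorphism $\Sigma_{\G'}\to\Sigma_\G$.
\end{thm}

The girth bound does not depend on the constants of the quasi-isometry. We deduce the next two results in Section~\ref{sec:app}.

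\begin{cor}\label{cor:class}
Let $\G$ and $\G'$ satisfy Standing Assumptions~\ref{SA}.
\begin{enumerate}
\item $W_\G$ and $W_{\G'}$ are quasi-isometric if and only if $\G$ and $\G'$ are isomorphic.
\item The quasi-isometry group of $W_\G$ is $\Aut(\Sigma_\G)$.
\item Every finitely generated group quasi-isometric to $W_\G$ acts geometrically on $\Sigma_\G$ and is abstractly commensurable to $W_\G$.
\end{enumerate}
\end{cor}

\begin{cor}\label{cor:generic}
For each $d\ge5$ there is a $g$ with the following property. Choose $\G$ uniformly among the $d$-regular graphs on $n$ vertices with girth at least $g$. With probability tending to $1$ as $n\to\infty$ (with $dn$ even), every quasi-isometry of $W_\G$ is at bounded distance from a left translation, and every finitely generated group quasi-isometric to $W_\G$ maps onto a finite-index subgroup of $W_\G$ with finite kernel.
\end{cor}

All these groups have Menger curve boundary \cite{DS}. The first step of the proof describes the conformal geometry of this boundary.

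\begin{thm}\label{thm:CLP}
If $\G$ satisfies Standing Assumptions~\ref{SA}, then $\partial W_\G$ has the combinatorial Loewner property. As $g\to\infty$ with $d$ and $\eps$ fixed, its Ahlfors regular conformal dimension tends to $1+\log_3(d-1)$.
\end{thm}

We prove Theorem~\ref{thm:CLP} in Section~\ref{sec:CLP}. In Section~\ref{sec:uniform} we show that all quasisymmetric homeomorphisms of $\partial W_\G$ satisfy one distortion bound. The idea is that the critical Sobolev energy of a function can be recovered from the components of the preimages of intervals. These are preserved by every homeomorphism. It follows that the quasi-isometry group is locally compact, and that $W_\G$ and $W_{\G'}$ are both lattices in it. In Section~\ref{sec:area} we compare the two Davis complexes by counting hyperbolic area. This shows that most squares correspond, and expansion improves ``most'' to ``all''.

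Our methods do not cover valence $3$ or $4$, irregular graphs, or small girth, and we have not tried to make $g$ explicit.

We now turn to earlier work. Farb, Hruska and Thomas \cite[Section 5.2]{FHT} pose the problem of computing the quasi-isometry groups of nonpositively curved polyhedral complexes. The closest results to ours concern Fuchsian buildings, whose quasi-isometries were determined by Bourdon and Pajot \cite{BP} and Xie \cite{Xie}. Bounds and Xie \cite{BX} deduced the analogue of Corollary~\ref{cor:class}(1) for thick generalised polygons. These graphs are very special, and have girth at most $16$. We know of no earlier theorem of this kind for Menger curve boundaries which does not go through buildings. The proofs for buildings use a Loewner metric attaining the conformal dimension; see Kleiner's survey \cite{Kle}. The combinatorial Loewner property does not in general supply such a metric \cite{AE}, and we do not use one.

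For groups which split, the classification in \cite{DT} was extended by Cashen and Martin \cite{CM} and Edletzberger \cite{Edl}. For Kleinian groups see Ha\"issinsky and Luo \cite{HL}. Huang \cite{Huang} classified the right-angled Artin groups with finite outer automorphism group, using flats. For generic few-relator groups, rigidity is known up to isomorphism \cite{Kap}.

Several ingredients are borrowed. The use of reflections and of parabolic limit sets to compare curve families is due to Bourdon and Kleiner \cite{BK}. They verified the combinatorial Loewner property for some special Coxeter groups, and expected it to be far from generic. Our upper bound for the conformal dimension is in the spirit of \cite{BK2}, and Lemma~\ref{lem:descent} adapts a chaining argument of Bonk and Kleiner \cite{BoK2}. Our energy is related to those of Mal\'y \cite{Maly} and of Murugan and Shimizu \cite{MS}. The area count follows the Gromov--Thurston proof of Mostow rigidity \cite{Thu}, combined with the mass transport principle \cite{BLPS}.

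\section{Background}\label{sec:back}

We collect what we need about expanders (Section~\ref{sec:exp}), the Davis complex (Section~\ref{sec:davis}) and combinatorial modulus (Section~\ref{sec:mod}).

\subsection{Conventions and expanders}\label{sec:exp}
Throughout, $\G$ satisfies Standing Assumptions~\ref{SA}, $W=W_\G$ and $\Sigma=\Sigma_\G$. We may assume $\eps\le1/2$. Put $Q_0=1+\log_3(d-1)$. The letter $K$ denotes constants which depend only on $d$ and $\eps$. The positive constants $C$ and $c$ may also depend on $\G$. We impose finitely many lower bounds on $g$, each depending only on $d$ and $\eps$.

\begin{lemma}\label{lem:exp}
\begin{enumerate}
\item Let $R\subset\G$ be empty or a subtree with at most $2d$ vertices, and let $1\le p\le Q_0+1$. If $\varphi$ is a real function on the vertices of $\G-R$ with median $m$, then
\[\sum_b|\varphi(b)-m|^p\le K\sum_{bb'}|\varphi(b)-\varphi(b')|^p,\]
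where the sums run over the vertices and the edges of $\G-R$.
\item Suppose that at most $d-1$ vertices, distinct from $a$ and $b$, together meet every cycle through the edge $ab$. Then they are the other $d-1$ neighbours of $a$, or those of $b$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $S$ contain at most half the vertices of $\G-R$. We claim that at least $\eps|S|/2$ edges of $\G-R$ leave $S$. At most $2d^2$ edges join $S$ to $R$, so this holds if $|S|\ge4d^2/\eps$. Otherwise $S\cup R$ spans a forest, as $g$ is large. Each component of $S$ is then a tree joined to $R$ by at most one edge, so at least $(d-2)|S|$ edges leave $S$. Now apply the claim to the superlevel sets of $(\varphi-m)_\pm^p$ and use H\"older's inequality.

(2) Delete the given vertices and the edge $ab$. Then $a$ and $b$ lie in different components. One of these, say $S\ni a$, has at most $n/2$ vertices. As $|\partial S|\le d^2$, we have $|S|\le d^2/\eps$. So $S$ is a tree and no outside vertex has two neighbours in $S$. Hence $(d-2)|S|+2=|\partial S|\le d$, and $S=\{a\}$.
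\end{proof}

\subsection{The Davis complex and its boundary}\label{sec:davis}
See \cite{Davis,BH} for this material. The complex $\Sigma$ has vertex set $W$. There is an edge of \emph{type} $b$ from $z$ to $zb$ for each vertex $b$ of $\G$, and a square of type $bb'$ at $z$ for each edge $bb'$. All vertex links are copies of $\G$. An induced subgraph $\Lambda$ gives a subgroup $W_\Lambda$ and a convex subcomplex $\Sigma_\Lambda$. Each \emph{wall} (hyperplane) is a $d$-regular tree and is the fixed set of a reflection.

Let $Z=\partial W$, with a visual metric of diameter less than $1$ which is comparable to $\alpha^{-(\cdot|\cdot)}$ for some $\alpha>1$. This space is doubling and $1$-dimensional. It is connected, because no vertex or edge separates $\G$. We write $\partial$ for limit sets in $Z$. The limit sets of walls are Cantor sets, and they are pairwise disjoint since $\G$ has no triangles or squares.

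For a wall $H$, the set $Z\setminus\partial H$ is the union of two \emph{open half-spaces}. The reflection in $H$ swaps them and fixes $\partial H$ pointwise. So $Z$ retracts onto each closed half-space by \emph{folding}, and closed half-spaces are connected.

Let $A_b(z)$ be the closed half-space on the side of $zb$ of the wall dual to the edge $[z,zb]$. If $D$ is a finite convex set of vertices, then the sets $A_b(z)$ with $z\in D$ and $zb\notin D$ cover $Z$. Two distinct ones meet exactly when they can be written as $A_b(z)$ and $A_{b'}(z)$, with $z\in D$ and $b,b'$ adjacent.

Let $|z|$ be the word length. The set $\In(z)=\{a:|za|<|z|\}$ is a vertex or an edge of $\G$ when $z\ne1$. Let $R(z)$ consist of $\In(z)$ and its neighbours. The \emph{children} of $z$ are the vertices $zb$ with $b\notin\In(z)$. The \emph{shadow} $\Sh(z)$ is the limit set of the descendants of $z$. It has diameter at most $C\alpha^{-|z|}$, and its complement lies in $\bigcup_{a\in\In(z)}A_a(z)$. Each closed half-space on the side of a wall away from $1$ equals $A_b(z)$ for some $z$ and some $b\notin R(z)$. It then lies in $\Sh(z)$ and has diameter comparable to $\alpha^{-|z|}$.

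For $\xi\in Z$ and $r\le1$, let $z(\xi,r)$ be the vertex at distance $\lfloor\log_\alpha(1/r)\rfloor$ along a geodesic ray from $1$ to $\xi$. We take the ray in $\Sigma_\Lambda$ when we are working with $\xi\in\partial W_\Lambda$. For $r>1$ put $z(\xi,r)=1$. The element $z(\xi,r)^{-1}$ multiplies distances in $B(\xi,r)$ by $1/r$, up to a bounded factor. The image of $B(\xi,r)$ contains a ball of radius $c$ about the image of $\xi$. If two balls have comparable radii and are within a comparable distance, the corresponding vertices are a bounded distance apart.

\begin{lemma}\label{lem:half}
There are a constant $\lambda$ and a finite list of half-spaces with the following property. If $r\le1/\lambda$, then $B(\xi,r)$ lies in an open half-space $A$ with $\overline A\subset B(\xi,\lambda r)$, and $A=z(\xi,\lambda r)A'$ for some $A'$ in the list.
\end{lemma}

\begin{proof}
A ray to $\xi$ crosses infinitely many walls, and at most one of them has $\xi$ in its limit set. So open half-spaces form a basis. Cover $Z$ by finitely many of diameter less than $c$, and take $\lambda$ large compared with the reciprocal of a Lebesgue number of this cover.
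\end{proof}

Since closed half-spaces are connected, $Z$ is linearly locally connected, and so it is path connected. By folding, any two points of a ball $B$ are joined by a curve in $\lambda B$.

\subsection{Combinatorial modulus}\label{sec:mod}
Let $\cU_k$ be the cover of $Z$ by the open balls of radius $\alpha^{-k}$ centred on a maximal $\alpha^{-k}$-separated set. A \emph{weight} is a function $\rho:\cU_k\to[0,\infty)$. The \emph{$\rho$-length} of $Y\subset Z$ is $L_\rho(Y)=\sum_{\beta\cap Y\neq\emptyset}\rho(\beta)$. A weight is \emph{admissible} for a curve family $\cF$ if every curve in $\cF$ has length at least $1$. The least value of $\sum\rho(\beta)^p$ over admissible weights is $\Mod_p(\cF,k)$. It changes by a bounded factor if we change $k$ by a bounded amount or move $\cF$ by a fixed element of $W$.

Let $\cF_0$ be the family of curves of diameter at least $d_0$, for a small fixed $d_0$. Put
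\[Q=\inf\{p\ge1:\Mod_p(\cF_0,k)\to0\}.\]
This number does not depend on $d_0$, and it is the Ahlfors regular conformal dimension \cite{BK,Car}. We write $\Mod=\Mod_Q$, and $\Mod(E,F,k)$ for the modulus of the curves joining $E$ to $F$. Let $\|\rho\|$ be the $\ell^Q$ norm, and let $\|\rho\|_Y$ be the norm of the restriction to the balls meeting $Y$. By definition, for every $\rho$ and $\cF$ some $\gamma\in\cF$ satisfies
\begin{equation}\label{eq:dual}
L_\rho(\gamma)\le\|\rho\|\Mod(\cF,k)^{-1/Q}.
\end{equation}

Put $N_k=\Mod(\cF_0,k)$ and $M_k=\max_{i\le k}N_i$. We use three facts.
\begin{enumerate}
\item[(M1)] $N_k\ge c$ and $\log M_k=o(k)$.
\item[(M2)] If $B$ has radius comparable to $\alpha^{-j}$, then $\Mod(B,Z\setminus2B,j+k)\le CM_k$.
\item[(M3)] For each $\delta>0$, a weight $\rho$ on $\cU_k$ has a \emph{refinement} $\tilde\rho$ on $\cU_{k+i}$ such that $\|\tilde\rho\|^Q\le C_\delta M_i\|\rho\|^Q$, and $L_\rho\le L_{\tilde\rho}$ on curves of diameter at least $\delta$. In particular these curves have modulus at most $C_\delta M_k$ on $\cU_k$.
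\end{enumerate}
The bound $N_k\ge c$ is a consequence of submultiplicativity \cite[Sections 1.3 and 3]{BK}. H\"older's inequality gives $N_k\le|\cU_k|^{1-Q/p}\Mod_p(\cF_0,k)^{Q/p}$ for all $p>Q$, which completes (M1). For (M2), rescale $2B$ by an element of $W$. For (M3) we may assume $\alpha^{-k}<\delta/4$. Take $\tilde\rho=\sum_\beta\rho(\beta)\rho_\beta$, where $\rho_\beta$ is optimal for the curves from $\beta$ to $Z\setminus2\beta$. The supports of the $\rho_\beta$ have bounded overlap.

\section{The combinatorial Loewner property}\label{sec:CLP}

In this section we prove Theorem~\ref{thm:CLP}. Call an induced subgraph \emph{small} if it has at most $(1-\eps)n$ vertices, and \emph{large} otherwise. We bound $Q$ from below in Section~\ref{sec:lower}. In Section~\ref{sec:tracks} we bound it from above, and show that the limit sets of small subgraphs are negligible. Section~\ref{sec:fold} deals with large subgraphs, and Section~\ref{sec:pfCLP} completes the proof.

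\subsection{A lower bound for the conformal dimension}\label{sec:lower}

\begin{prop}\label{prop:lower}
Let $0<\eta<1$. If $g$ is large in terms of $d$, $\eps$ and $\eta$, then $Q\ge Q_0-\eta$.
\end{prop}

\begin{proof}
Put $p=Q_0-\eta$ and $\kappa=3^{p-1}/(d-1)=3^{-\eta}$. Fix $z_0,z_1\in W$ with disjoint shadows. For large $k$, let $\rho$ be a weight on $\cU_k$ admissible for the curves joining these shadows. Let $u=0$ on $\Sh(z_0)$. Elsewhere let $u(\xi)$ be the least $\rho$-length of a curve from $\Sh(z_0)$ to $\xi$.

For $|z|=k$, let $m(z)$ be a value of $u$ on $\Sh(z)$. Working downwards, for $|z|<k$ let $m(z)$ be a median of the values at the children of $z$, chosen to equal one of them. Then $m(z)\in u(\Sh(z))$, so $m(z_0)=0$ and $m(z_1)\ge1$.

For $b\notin\In(z)$ put $\Delta(z,b)=|m(zb)-m(z)|^p$. The \emph{depth} of $(z,b)$ is the distance in $\G$ from $b$ to $\In(z)$. Let $X_j$ be the sum of $\Delta(z,b)$ over the pairs of depth one with $|z|=j$. Nearby points are joined by short curves, so $X_{k-1}\le C\sum\rho^p$.

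For $|z|=j\le k-2$ put
\[Y(z)=\sum_{bb'\subset\G-\In(z)}\big(\Delta(zb,b')+\Delta(zb',b)\big).\]
The pairs on the right have depth one. Each pair $(y,b')$ of depth one occurs for exactly one $z$, since $b'$ has exactly one neighbour in $\In(y)$. So $\sum_{|z|=j}Y(z)=X_{j+1}$. Lemma~\ref{lem:exp}(1) gives
\begin{equation}\label{eq:deep}
\sum_{b\notin\In(z)}\Delta(z,b)\le KY(z).
\end{equation}

Fix $J$ with $q=\kappa+K\kappa^{J-1}<1$, and let $g>2J+3$. If $(z,b)$ has depth $i<J$, then $b$ has $d-1$ neighbours $b'$ of depth $i+1$, and $b$ is the only neighbour of $b'$ of depth $i$. Going round the square of type $bb'$ and averaging over $b'$ gives
\[\Delta(z,b)\le\kappa\sum_{b'}\big(\Delta(z,b')+\Delta(zb',b)+\Delta(zb,b')\big).\]
Iterate this from depth $1$ to depth $J$, and bound the terms of depth $J$ by \eqref{eq:deep}. The pairs of depth one at $z$ then contribute at most $qY(z)$. Hence $X_j\le qX_{j+1}$.

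Now apply \eqref{eq:deep} along geodesics from $1$ to $z_0$ and to $z_1$. We get $1\le Cq^k\sum\rho^p$. So the $p$-modulus of our family tends to infinity, and $Q\ge p$.
\end{proof}

\subsection{Random tracks}\label{sec:tracks}
A \emph{gallery} is a sequence $e_0,\sigma_1,e_1,\sigma_2,\dots$ in which $e_{i-1}$ and $e_i$ are distinct edges of the square $\sigma_i$, and $\sigma_{i+1}\neq\sigma_i$. Each step either goes \emph{straight}, to the opposite edge, or \emph{turns} about a vertex.

\begin{lemma}\label{lem:count}
There is $\kappa_1=\kappa_1(d,\eps)<1$ such that, for small $\Lambda$, at most $C(3(d-1)\kappa_1)^i$ galleries of length $i$ in $\Sigma_\Lambda$ start at a given edge.
\end{lemma}

\begin{proof}
Record the type $a$ of the current edge and the type $ab$ of the last square as a directed edge $(a,b)$. A step replaces $b$ by another neighbour $b'$ of $a$ in $\Lambda$. It then gives $(a,b')$ in one way and $(b',a)$ in two ways.

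Consider the following operators on $\ell^2$ of the directed edges of $\G$. Let $S$ average over $b'\ne b$, let $F$ reverse edges, and let $\Pi$ restrict to edges of $\Lambda$. It suffices to bound the norm of $\frac13(1+2F)\Pi S\Pi$ away from $1$. The operator $S$ is symmetric. It fixes the functions of the first coordinate, and its other eigenvalue is $-1/(d-1)$. The operator $\frac13(1+2F)$ fixes symmetric functions, and its other eigenvalue is $-1/3$.

So if the norm exceeds $1-\delta$, there is a unit vector within $O(\sqrt\delta)$ both of a symmetric function and of a function $\psi(a)$ supported on $\Lambda$. Then $\sum_{ab}|\psi(a)-\psi(b)|^2\le K\delta\sum\psi(a)^2$, if $\delta$ is small. But every $T\subset\Lambda$ has $|\partial T|\ge\eps\min(|T|,n-|T|)\ge\eps^2|T|$. Cheeger's inequality now bounds $\delta$ from below.
\end{proof}

From now on fix $0<\eta<1$ with $3^{2\eta}\kappa_1\le1$. It can be taken as small as we like.

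\begin{prop}\label{prop:upper}
If $g$ is large, then:
\begin{enumerate}
\item $Q\le Q_0+\eta$.
\item Let $\Lambda$ be small, $w\in W$ and $\delta>0$. Then $\partial(wW_\Lambda)$ has a neighbourhood $O$ such that the curves of $\cF_0$ contained in $O$ have modulus at most $\delta M_k$ on $\cU_k$, for all large $k$.
\end{enumerate}
\end{prop}

\begin{proof}
For (1) let $X=\Sigma$ and $p=Q_0+\eta$. For (2) let $X=w\Sigma_\Lambda$ and $p=Q_0-\eta$. We construct weights $t_\ell$ on $\cU_\ell$ with $\sum t_\ell^p\to0$, for which every continuum in $\partial X$ of diameter at least $d_0$ has length at least $1$.

Any two points of $\partial X$ lie in opposite open half-spaces of a wall crossing $X$. By compactness it is enough to treat the continua meeting two fixed compact sets $E,F\subset\partial X$, which lie in opposite open half-spaces of such a wall $H$.

Fix an edge $e_0$ of $X$ dual to $H$, and $J$ with $(3/2)^{(Q_0+1)/J}<3^{\eta/2}$. Call a gallery in $X$ from $e_0$ \emph{allowed} if its first $I$ steps are straight and it never turns more than $J$ times in succession about one vertex. Here $I$ is large and may depend on $E$ and $F$.

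Glue the squares of the allowed galleries into an abstract tree of squares $Y$. Its vertex links are trees of diameter at most $2J+3$. For $g\ge2J+5$ they embed in $\G$ as induced subgraphs. So $Y\to\Sigma$ is a local isometry, and hence embeds $Y$ as a convex subcomplex. In particular, distinct allowed galleries end at distinct edges, and allowed galleries are uniform quasigeodesics.

We grow a random set of edges $\tau$, starting with $e_0$. From each edge reached, enter every new square of $X$ containing it, and leave by an edge chosen uniformly among the allowed exits. Each square of $X$ contains $0$ or $2$ edges of $\tau$. So $\tau$ is the coboundary of a set $S$ of vertices of $X$.

A geodesic ray from $e_0$ which meets an edge of $Y$ beyond step $I$ passes through a distant edge dual to $H$. Its endpoint is therefore close to $\partial H$. So for large $I$ the rays from $e_0$ to $E\cup F$ avoid such edges, and along these rays $S$ agrees with one side of $H$. Thus $E$ lies in the limit set of $S$ and $F$ in that of its complement, or conversely. These two limit sets cover $\partial X$ and meet only in $\partial\tau$. Hence every continuum in $\partial X$ meeting $E$ and $F$ meets $\partial\tau$. We take
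\[t_\ell(\beta)=\mathbb P(\beta\cap\partial\tau\ne\emptyset).\]

An edge $e$ at the end of an allowed gallery of length $i$ has $\mathbb P(e\in\tau)\le C3^{-i}(3/2)^{i/J}$. There are at most $C(3(d-1))^i$ such edges, with an extra factor $\kappa_1^i$ in case (2). Our choices of $p$, $\eta$ and $J$ give $\sum_e\mathbb P(e\in\tau)^p<\infty$. If $\partial\tau$ meets $\beta=B(\xi,\alpha^{-\ell})$, then $\tau$ contains an edge within bounded distance of $z(\xi,\alpha^{-\ell})$. So $\sum t_\ell^p$ is bounded by a constant times a tail of this series, and tends to $0$.

This proves (1). In case (2) we have $Q\ge p$ by Proposition~\ref{prop:lower}, so $\|t_\ell\|\to0$. Fix a large $\ell$. The balls of $\cU_\ell$ are open, so a Hausdorff limit argument shows that $t_\ell$ is admissible for the curves of $\cF_0$ in some neighbourhood of $\partial X$. Now refine $t_\ell$ by (M3).
\end{proof}

\subsection{Folding curves}\label{sec:fold}
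Let $\Lambda$ be large and put $P=W_\Lambda$. Let $\cW$ be a finite set of walls whose reflections generate $P$. Let $\cG(\cW)$ be the family of curves which meet the limit set of every wall in $\cW$. Their diameters are bounded below. Constants in this subsection may depend on $\cW$.

Fix $H_0\in\cW$, and choose a point $x_\gamma\in\gamma\cap\partial H_0$ for each $\gamma\in\cG(\cW)$. The group $P$ is non-elementary and does not stabilise $H_0$, so $\partial P\not\subset\partial H_0$. Hence $P$ moves $\partial H_0$ into any ball centred on $\partial P$. By rescaling and compactness, for each ball $B=B(\xi,r)$ with $\xi\in\partial P$ we can choose $w_B\in P$ with $w_B\partial H_0\subset B$, at bounded distance from $z(\xi,r)$. For $r\ge1$ take $w_B=1$. We call $\gamma(B)=w_Bx_\gamma\in B$ the \emph{anchor} of $\gamma$ in $B$.

\begin{lemma}\label{lem:link}
Let $B,B'\subset B(\xi,r)$ be balls centred on $\partial P$. Suppose that $r$ and both radii lie between $\delta\alpha^{-j}$ and $\alpha^{-j}/\delta$. For each weight $\rho$ on $\cU_{j+k}$ there is a weight $\rho'$ on $\cU_k$, with $\|\rho'\|\le C_\delta\|\rho\|_{B(\xi,\lambda r)}$, such that for every $\gamma\in\cG(\cW)$ the anchors $\gamma(B)$ and $\gamma(B')$ are joined by a curve of $\rho$-length at most $L_{\rho'}(\gamma)$.
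\end{lemma}

\begin{proof}
Write $w_B^{-1}w_{B'}=s_1\cdots s_m$, where the $s_i$ are reflections in walls of $\cW$ and $m$ is bounded. Each $s_i$ fixes a point of $\gamma$. So the union of the curves $w_Bs_1\cdots s_i\gamma$ is connected, and it contains both anchors.

Fold this union into the half-space $\overline A=z\overline{A'}$ given by Lemma~\ref{lem:half}, where $z=z(\xi,\lambda r)$. If $r>1/\lambda$, take $A=A'=Z$ and do not fold. The anchors do not move. We obtain a curve joining them in $z(\overline{A'}\cap T\gamma)$, where $T\subset W$ is a finite set depending only on $\delta$.

Let $\rho'(\beta)$ be the sum of $\rho$ over the balls which meet $z(\overline{A'}\cap T\beta)$. The elements of $T$ are bi-Lipschitz, and $z$ scales $\overline{A'}$ by a factor comparable to $\alpha^{-j}$. So each such sum has boundedly many terms, and each term occurs in boundedly many sums.
\end{proof}

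\begin{lemma}\label{lem:descent}
Let $Y\subset\partial P$ be uniformly perfect, and let $B$ be a ball centred on $Y$ of radius $\alpha^{-j}\le\diam Y$. For each weight $\rho$ on $\cU_{j+k}$ there is a weight $\rho'$ on $\cU_k$, with $\|\rho'\|\le C\|\rho\|$, such that for every $\gamma\in\cG(\cW)$ the anchor $\gamma(B)$ is joined to $Y$ by a curve of $\rho$-length at most $L_{\rho'}(\gamma)$. The constant depends on $Y$ only through its uniform perfectness constant.
\end{lemma}

\begin{proof}
There is an integer $D$ such that each ball centred on $Y$, of radius $r\le\diam Y$, contains two balls centred on $Y$ of radius $\alpha^{-D}r$ whose $\lambda$-dilates lie inside it and are more than $2\alpha^{-D}r$ apart. Put $I=\lfloor k/D\rfloor$. Choosing the lighter of the two balls each time, we obtain $B=B_0\supset\dots\supset B_I$, centred on $Y$, with radii $\alpha^{-j-Di}$ and $\|\rho\|_{\lambda B_i}^Q\le2^{-i}\|\rho\|^Q$.

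Apply Lemma~\ref{lem:link} to $B_i$ and $B_{i+1}$, and refine the resulting weight from $\cU_{k-Di}$ to $\cU_k$. This gives a weight $\rho'_i$ with $\|\rho'_i\|^Q\le C2^{-i}M_{Di}\|\rho\|^Q$.

Finally, $\gamma(B_I)$ is joined to the centre of $B_I$ by a curve in $\lambda B_I$. Its $\rho$-length is at most $C2^{-I/Q}\|\rho\|$. Let $\rho'_I$ be this number times an optimal weight for $\cG(\cW)$ on $\cU_k$. Then $\|\rho'_I\|^Q\le C2^{-I}M_k\|\rho\|^Q$. By (M1), the weight $\rho'=\sum_i\rho'_i$ has norm at most $C\|\rho\|$.
\end{proof}

\begin{lemma}\label{lem:grow}
There is a finite set of walls $\cW'$, whose reflections generate $W$, such that $\Mod(\cG(\cW),k)\le C\Mod(\cG(\cW'),k)$ for all $k$.
\end{lemma}

\begin{proof}
Suppose $\Lambda\ne\G$. By Standing Assumptions~\ref{SA}(3), some vertex $v\notin\Lambda$ has at least three neighbours in $\Lambda$. They generate a non-elementary quasiconvex subgroup. Its limit set $Y$ is uniformly perfect, and it lies both in $\partial P$ and in the limit set of the wall $H_v$ of the reflection $v$.

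Fix a small ball $B$ centred on $Y$, and let $\rho$ be admissible for $\cG(\cW\cup\{H_v\})$. Given $\gamma\in\cG(\cW)$, join $x_\gamma$ to $\gamma(B)$ by Lemma~\ref{lem:link}, and join $\gamma(B)$ to $Y$ by Lemma~\ref{lem:descent}. The union of these curves with $\gamma$ is a curve in $\cG(\cW\cup\{H_v\})$. So the two lemmas produce an admissible weight for $\cG(\cW)$ of norm at most $C\|\rho\|$, at a level differing by a bounded amount. Now replace $\Lambda$ by $\Lambda\cup\{v\}$ and repeat.
\end{proof}

\begin{lemma}\label{lem:bounded}
If the reflections in $\cW$ generate $W$, then $m_k=\Mod(\cG(\cW),k)$ is bounded.
\end{lemma}

\begin{proof}
Let $j$ be large. Let $\rho$ be a weight on $\cU_{j+k}$, admissible for curves of diameter at least $d_0/2$, with $\|\rho\|^Q\le CM_{j+k}$. For $\beta\in\cU_j$ put $\hat\rho(\beta)=\|\rho\|_{3\lambda\beta}$. By \eqref{eq:dual}, some $\zeta\in\cF_0$ has $L_{\hat\rho}(\zeta)\le C\|\rho\|N_j^{-1/Q}$.

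Apply Lemma~\ref{lem:link} to every intersecting pair of balls of $\cU_j$ which meet $\zeta$, and let $\rho'$ be the sum of the resulting weights. Then $\|\rho'\|\le CL_{\hat\rho}(\zeta)$. For each $\gamma\in\cG(\cW)$, the linking curves have connected union of diameter at least $d_0/2$. So $\rho'$ is admissible for $\cG(\cW)$.

It follows that $m_kN_j\le CM_{j+k}$ for all large $j$, and hence that $m_kM_j\le CM_{j+k}$. If $m_k>C$ for some $k$, then $M_j$ grows exponentially. This contradicts (M1).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:CLP}}\label{sec:pfCLP}
A wall \emph{cuts} a set if the set meets both of its open half-spaces. The next lemma is a version of a result of \cite{BK}.

\begin{lemma}\label{lem:hull}
For each non-degenerate continuum $Y\subset Z$ there are $w$ and $\Lambda$ such that $Y\subset\partial(wW_\Lambda)$ and the reflections in the walls cutting $Y$ generate $wW_\Lambda w^{-1}$.
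\end{lemma}

\begin{proof}
Call a point of $Y$ generic if it lies in the limit set of no wall. By Baire's theorem, generic points are dense in $Y$. For each wall which does not cut $Y$, take the side containing the generic points. Let $D$ be the convex set of vertices lying on all these sides. It contains every combinatorial geodesic between two generic points. So the walls dual to edges of $D$ are exactly those which cut $Y$.

Take $w\in D$, and let $\Lambda$ be spanned by the types of the edges of $D$. Then $D\subset wW_\Lambda$, so $Y\subset\partial(wW_\Lambda)$. The group generated by the reflections in edges of $D$ lies in $wW_\Lambda w^{-1}$, and it moves $w$ to every vertex of $D$. So it contains $wbw^{-1}$ for each $b\in\Lambda$.
\end{proof}

The following two estimates are the combinatorial Loewner property of \cite{BK}. Together with Propositions~\ref{prop:lower} and~\ref{prop:upper}(1), they prove Theorem~\ref{thm:CLP}.

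\begin{prop}\label{prop:CLP}
\begin{enumerate}
\item[(L1)] For each $t$ there is $c_t>0$ such that $\Mod(E,F,k)\ge c_t$ whenever $E$ and $F$ are continua with $r=\min(\diam E,\diam F)\ge\alpha^{-k}$ and $\dist(E,F)\le tr$.
\item[(L2)] $\Mod(B,Z\setminus tB,k)\le C(\log t)^{1-Q}$ whenever $t\ge2$ and $B$ has radius at least $\alpha^{-k}$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix $\delta>0$, and apply Lemma~\ref{lem:hull} to each continuum $Y$ of diameter at least $d_0$.

Suppose $\Lambda$ is small. Then $Y$ lies in one of the finitely many sets $\partial(wW_\Lambda)$ of diameter at least $d_0$. By Proposition~\ref{prop:upper}(2), these sets have neighbourhoods such that the curves of $\cF_0$ lying in one of them have total modulus at most $\delta M_k$.

Suppose $\Lambda$ is large. Then $wW_\Lambda w^{-1}$ is generated by the reflections in finitely many walls which cut $Y$. Every curve near $Y$ meets the limit sets of these walls. We apply Lemma~\ref{lem:grow} after translating by $w^{-1}$.

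The space of such continua is compact in the Hausdorff metric. So for large $k$,
\begin{equation}\label{eq:main}
N_k\le\delta M_k+C_\delta\max_{\cW}\Mod(\cG(\cW),k),
\end{equation}
where $\cW$ runs over a finite list of finite sets of walls, each generating $W$.

Taking $\delta=1/2$ and using Lemma~\ref{lem:bounded} shows that $M_k$ is bounded. Then (L2) follows from (M2), by averaging the optimal weights of about $\log t$ disjoint annuli.

Next take $\delta$ so small that $\delta M_k\le N_k/2$ for all $k$. By \eqref{eq:main}, for each $k$ some $\cW$ in the list has $\Mod(\cG(\cW),k)\ge c$. To prove (L1), choose $j$ with $\alpha^{-j}\le r$ and $\alpha^{-j}$ comparable to $r$. Take balls of radius $\alpha^{-j}$ centred at a closest pair of points of $E$ and $F$. Link their anchors by Lemma~\ref{lem:link}, and join the anchors to $E$ and $F$ by Lemma~\ref{lem:descent}. An admissible weight $\rho$ for the curves from $E$ to $F$ then gives an admissible weight for $\cG(\cW)$, on $\cU_{k-j}$, of norm at most $C_t\|\rho\|$.
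\end{proof}

\section{A uniform bound for quasisymmetric maps}\label{sec:uniform}

The goal of this section is the following theorem.

\begin{thm}\label{thm:uniform}
The quasisymmetric homeomorphisms of $Z$ are quasi-M\"obius with one common distortion function.
\end{thm}

In Section~\ref{sec:energy} we define an energy which computes modulus. In Section~\ref{sec:plaques} we show that it is comparable to a topological invariant. The theorem is deduced in Section~\ref{sec:pfuniform}. No constant in this section depends on the functions considered.

\subsection{Energy}\label{sec:energy}
Let $u:Z\to\mathbb R$ be continuous, and let $\osc_Bu$ be its oscillation on the closed ball with the same centre and radius as $B$. Carath\'eodory's construction gives a Borel measure
\[\mu_u(S)=\lim_{\delta\to0}\ \inf\Big\{\sum_i(\osc_{2B_i}u)^Q\ :\ \text{the open balls $B_i$ cover $S$ and have radii}<\delta\Big\}.\]

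\begin{lemma}\label{lem:energy}
Let $S$ be compact. Suppose each curve of $\cF$ has a subcurve in $S$ on which $u$ oscillates by at least $s>0$. Then $\limsup_k\Mod(\cF,k)\le Cs^{-Q}\mu_u(S)$.
\end{lemma}

\begin{proof}
Take a nearly optimal finite cover of $S$ by balls $B_i$, so small that $s_i=\osc_{2B_i}u<s$. Let $\rho_i$ be optimal for the curves from $B_i$ to $Z\setminus2B_i$, and put $\rho=\max_is_i\rho_i$. By (L2), $\|\rho\|^Q\le C\sum s_i^Q$.

Let $\gamma\subset S$ be one of the subcurves. For the balls $B_i$ meeting $\gamma$, consider the convex hull of the values of $u$ on the closed double of $B_i$. These intervals cover $u(\gamma)$, so some disjoint subfamily has total length at least $s/2$. The corresponding closed doubles are disjoint, and $\gamma$ leaves each of them. Hence $L_\rho(\gamma)\ge s/2$ for large $k$, independently of $\gamma$.
\end{proof}

Call $u$ \emph{monotone} if the diameters of the components of the sets $\{u\ge t\}$ and $\{u\le t\}$, for $t\in\mathbb R$, are bounded below by a positive number. This property is preserved by homeomorphisms of $Z$.

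Suppose two continua each meet both $\overline B(x,r)$ and $Z\setminus B(x,2r)$. Apply (L1) to subcontinua crossing the annulus between these sets, and use (L2) to discard the curves which come very close to $x$ or go far from it. We find a constant $\lambda_1$ such that, when $\alpha^{-k}\le r/\lambda_1$,
\begin{equation}\label{eq:shell}
\text{the curves joining the continua in $\overline B(x,\lambda_1r)\setminus B(x,r/\lambda_1)$ have modulus at least $c$.}
\end{equation}
If $u$ is monotone and $B$ is small, apply this to continua through a maximum and a minimum of $u$ on the closed ball. Lemma~\ref{lem:energy} gives
\begin{equation}\label{eq:PI}
(\osc_Bu)^Q\le C\mu_u(2\lambda_1B).
\end{equation}

\begin{lemma}\label{lem:exist}
Let $E$ and $F$ be disjoint non-degenerate continua. There is a monotone $u$, equal to $0$ on $E$ and $1$ on $F$, such that $\mu_u(Z)\le C\liminf_k\Mod(E,F,k)$ and $\mu_{u\circ h^{-1}}(Z)<\infty$ for every quasisymmetric $h:Z\to Z$.
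\end{lemma}

\begin{proof}
Let $\kappa$ be the lower limit, which is finite by (L2), and pass to a subsequence realising it. Let $v_k:\cU_k\to[0,1]$ minimise $\sum|v(\beta)-v(\beta')|^Q$, summed over intersecting pairs, subject to being $0$ on the balls meeting $E$ and $1$ on those meeting $F$. The truncated distance from $E$, for an optimal weight, shows that the minimum is at most $C\Mod(E,F,k)$. Let $\nu_k$ be the measure which places each term of the sum at the centre of $\beta$.

By the maximum principle, each $\beta$ is joined to $E$ or $F$ by a chain of balls on which $v_k\ge v_k(\beta)$, and by one on which $v_k\le v_k(\beta)$. Continuing along $E$ or $F$, we may assume these chains have diameter bounded below. A chain can be traced by a curve lying within $C\alpha^{-k}$ of it.

Let $\beta_\pm$ meet a small ball $B(x,r)$, with $r$ much larger than $\alpha^{-k}$. Trace the upper chain of $\beta_+$ and the lower chain of $\beta_-$. Weight each ball by the sum of the differences of $v_k$ within $C\alpha^{-k}$ of it. Then any curve joining the two traces has length at least $v_k(\beta_+)-v_k(\beta_-)$. So \eqref{eq:shell} gives
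\[|v_k(\beta_+)-v_k(\beta_-)|^Q\le C\nu_k\big(B(x,2\lambda_1r)\setminus B(x,r/2\lambda_1)\big).\]
The same holds for every larger radius up to a fixed size. Using disjoint shells, we see that the left side is $O(1/\log(1/r))$.

Hence a subsequence of the $v_k$ converges uniformly to a continuous function $u$, and $\nu_k$ converges weakly to a measure $\nu$ with $\nu(Z)\le C\kappa$. Hausdorff limits of the chains show that $u$ is monotone. Also $(\osc_Bu)^Q\le C\nu(5\lambda_1B)$ for small balls $B$.

Now let $h$ be quasisymmetric. For $\beta\in\cU_k$, the preimage under $h$ of the closed double of $\beta$ lies in a ball $B_\beta$ with $h(5\lambda_1B_\beta)\subset C_h\beta$. So the balls $5\lambda_1B_\beta$ have bounded overlap, and $\mu_{u\circ h^{-1}}(Z)\le C_h\nu(Z)$. The case $h=\mathrm{id}$ gives the remaining claim.
\end{proof}

\subsection{Plaques}\label{sec:plaques}
The \emph{plaque} of $u$ of \emph{height} $s$ at $x$ is the component of $\{|u-u(x)|<s\}$ containing $x$. It is open and path connected. Define
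\[T(u)=\lim_{\delta\to0}\ \sup\sum_is_i^Q,\]
where the supremum is over families of disjoint plaques of heights $s_i$ and diameters less than $\delta$. Clearly $T(u\circ h^{-1})=T(u)$ for every homeomorphism $h$.

A linear function on the plane has no bounded plaques. The key point is that nothing similar happens in $Z$.

\begin{lemma}\label{lem:plaque}
There is $L\ge2\lambda_1$ such that for each $D$ there is $c>0$ with the following property. Let $u$ be monotone, let $B$ be a sufficiently small ball, and put $s=\osc_Bu$. If $s>0$ and $\mu_u(LB)\le Ds^Q$, then $LB$ contains a plaque of height $cs$.
\end{lemma}

\begin{proof}
For $z\in W$ and $b\notin R(z)$, let $\omega(z,b)$ be the oscillation of $u$ on $A_b(z)$. Put $\cE(z)=\sum_{b\notin R(z)}\omega(z,b)^Q$. By Lemma~\ref{lem:half}, $B$ lies in some $A_b(z_0)$ with $b\notin R(z_0)$ and with $\alpha^{-|z_0|}$ comparable to the radius of $B$. Let $S_i$ be the sum of $\cE(z)$ over the descendants $z$ of $z_0$ with $|z|=|z_0|+i$. For large enough $L$ we have $\Sh(z_0)\subset LB$. By \eqref{eq:PI} and bounded overlap we also have
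\begin{equation}\label{eq:Si}
s^Q\le S_0,\qquad S_i\le C\mu_u(LB)\le CDs^Q\quad\text{for all }i.
\end{equation}

Suppose that no plaque of height $\tau$ lies in $LB$. Say that a level $t\in\mathbb R$ \emph{traverses} $z$ if there are at least $g/2$ vertices $b\notin R(z)$ for which $A_b(z)$ contains a point with $|u-t|\le\tau$. Let $\delta(z)$ be the diameter of the set of such levels, or $0$ if there are none.

\emph{Step 1: $\delta(z)^Q\le K(\tau^Q+\cE(z)/g)$.} For $b\notin R(z)$, choose a value $\varphi(b)$ of $u$ on $A_b(z)$. Let $m$ be a median of $\varphi$. The half-spaces of adjacent vertices meet, so Lemma~\ref{lem:exp}(1) gives $\sum_b|\varphi(b)-m|^Q\le K\cE(z)$. If $t$ traverses $z$, then $|t-m|\le\tau+\omega(z,b)+|\varphi(b)-m|$ for at least $g/2$ vertices $b$. Step 1 follows by averaging over them.

\emph{Step 2: if $z$ is a descendant of $z_0$ and $b\notin R(z)$, then $\omega(z,b)\le\sum_{b'}\delta(zb')$, where $b'$ runs over the neighbours of $b$.} The set $u(A_b(z))$ is an interval. So it suffices to show that each $t$ in it traverses some $zb'$.

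The plaque at a point of $A_b(z)$ with value $t$ leaves $\Sh(z)$. So there is a curve $\gamma$ from $A_b(z)$ to $A_a(z)$, for some $a\in\In(z)$, on which $|u-t|<\tau$. Note that $a$ is neither equal nor adjacent to $b$.

Consider the convex set consisting of $z$ and the $d$ vertices $zb'$. The nerve of the corresponding cover of $Z$ is built from a central copy of $\G$ with the neighbours of $b$ deleted. For each $b'$, a copy of $\G-b'$ is attached along the neighbours of $b'$. The half-spaces meeting $\gamma$ contain a simple path in this nerve from $b$ to $a$. The vertex $b$ is isolated in the central copy. So this path begins by crossing some $\G-b'$, from $b$ to another neighbour of $b'$. That portion has at least $g-1$ vertices, and at most $2d$ of them lie in $R(zb')$. Hence $t$ traverses $zb'$.

Each $b'$ has $d$ neighbours, and each vertex of $W$ is a child of at most two vertices. So Steps 1 and 2 give $S_i\le(K/g)S_{i+1}+Kn^{i+1}\tau^Q$. Here $K$ is independent of $\G$ because $Q\le Q_0+1$. Take $g\ge2K$. By \eqref{eq:Si},
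\[s^Q\le2^{-i}CDs^Q+C_i\tau^Q.\]
Choosing $i$ with $2^{-i}CD\le1/2$ gives a lower bound for $\tau/s$ which depends only on $D$ and $\G$.
\end{proof}

\begin{prop}\label{prop:top}
If $u$ is monotone and $\mu_u(Z)<\infty$, then $c\mu_u(Z)\le T(u)\le C\mu_u(Z)$.
\end{prop}

\begin{proof}
Write $\mu=\mu_u$. For the upper bound it suffices to show that a small plaque $U$, of height $s$ at $x$, has $s^Q\le C\mu(U)$. Assume $u(x)=0$. Let $r$ be the infimum of the radii of closed balls about $x$ which contain a continuum through $x$ on which $|u|$ reaches $s/2$. Then $0<r\le\diam U$. By symmetry assume that $u=s/2$ somewhere in $B(x,2r)$.

By monotonicity there is a continuum $F\subset\{u\ge s/2\}$ of diameter at least $r$ meeting $B(x,2r)$. There is also a continuum $E\subset\{u\le0\}\cap\overline B(x,r/2)$ through $x$, of diameter at least $r/2$. By the choice of $r$ we have $u>-s/2$ on $E$.

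Stop a curve from $E$ to $F$ when $u$ first reaches $s/2$ or $-3s/4$. On this subcurve $u$ oscillates by at least $s/4$. It lies in the component of $\{|u|\le3s/4\}$ containing $x$, which is a compact subset of $U$. Now (L1) and Lemma~\ref{lem:energy} give $s^Q\le C\mu(U)$.

For the lower bound assume $\mu(Z)>0$. There is a constant $D$, depending only on $L$ and $Z$, such that $\mu$-almost every point is the centre of arbitrarily small balls with $\mu(50LB)\le D\mu(B)$. Indeed, at any other point $\mu(B(x,r))=O(r^N)$ with $N$ exceeding the doubling dimension of $Z$, and such points form a null set.

By the $5r$-covering lemma, choose disjoint balls $B_i$ of this kind, with very small radii, such that the $5B_i$ cover almost all of $Z$. Put $s_i=\osc_{10B_i}u$. The definition of $\mu$ gives $\sum s_i^Q\ge\mu(Z)/2$. Discard the balls with $s_i^Q<\mu(B_i)/4$. The rest still have $\sum s_i^Q\ge\mu(Z)/4$. By \eqref{eq:PI}, $s_i^Q\le CD\mu(B_i)$, so they have $\sum\mu(B_i)\ge c\mu(Z)$.

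Apply the covering lemma again, to the remaining balls $10LB_i$. We obtain a subfamily for which the $10LB_i$ are disjoint and $\sum\mu(B_i)\ge c\mu(Z)/D$. Each satisfies $\mu(10LB_i)\le4Ds_i^Q$. By Lemma~\ref{lem:plaque}, $10LB_i$ contains a plaque of height $cs_i$. Hence $T(u)\ge c\mu(Z)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:uniform}}\label{sec:pfuniform}
Let $h$ be quasisymmetric, let $E$ and $F$ be disjoint non-degenerate continua, and take $u$ from Lemma~\ref{lem:exist}. Then $u'=u\circ h^{-1}$ is monotone and $\mu_{u'}(Z)<\infty$. Lemma~\ref{lem:energy} and Proposition~\ref{prop:top} give
\[\limsup_k\Mod(hE,hF,k)\le C\mu_{u'}(Z)\le CT(u')=CT(u)\le C\liminf_k\Mod(E,F,k),\]
with constants independent of $h$.

The relative distance of $E$ and $F$ is $\dist(E,F)/\min(\diam E,\diam F)$. By (L1) and (L2), if it is large then so is the relative distance of $hE$ and $hF$, uniformly in $h$. In a linearly locally connected space, a cross-ratio is small exactly when the two pairs of points lie in continua at large relative distance, quantitatively. A bijection of a connected doubling space whose inverse keeps small cross-ratios small is quasi-M\"obius, quantitatively. These two facts are \cite[Lemmas 2.10 and 3.3]{BoK}, and applying them to $h^{-1}$ proves the theorem.\qed

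\section{Quasi-isometries are isomorphisms}\label{sec:area}

We now prove Theorem~\ref{thm:main}. Section~\ref{sec:classes} attaches to each square a cohomology class of the boundary. Section~\ref{sec:straight} contains the hyperbolic geometry, and Section~\ref{sec:average} contains the averaging argument.

\subsection{The class of a square}\label{sec:classes}
There is a natural isomorphism $H^2_c(\Sigma;\F)\cong\check H^1(Z;\F)$ \cite{BM}. We write $[\sigma]$ for the class of the cochain supported on a square $\sigma$. These classes generate the group.

\begin{lemma}\label{lem:class}
If the classes of a nonempty set $\mathcal S$ of at most $d$ squares sum to zero, then $\mathcal S$ consists of the $d$ squares containing some edge. In particular the classes of squares are nonzero and distinct.
\end{lemma}

\begin{proof}
Let $\sigma\in\mathcal S$ have type $ab$ and contain the vertex $w$. Let $O$ be a cycle of $\G$ through $ab$, and let $W_O$ be generated by its vertices. The squares in $wW_O$ whose type is an edge of $O$ form a locally finite mod $2$ cycle containing $\sigma$. So this cycle contains another square of $\mathcal S$.

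For each other $\sigma_i\in\mathcal S$, let $T_i\supsetneq\{a,b\}$ be the smallest set of generators with $\sigma_i\subset wW_{T_i}$. However we choose $v_i\in T_i\setminus\{a,b\}$, the vertices $v_i$ meet every cycle through $ab$. By Lemma~\ref{lem:exp}(2), $|\mathcal S|=d$. After possibly swapping $a$ and $b$, we also get $T_i=\{a,b,b_i\}$, where the $b_i$ are the other neighbours of $a$.

Thus the squares of $\mathcal S$ lie along one wall, of type $a$. View them as edges of this tree, coloured by the neighbours of $a$. The other squares lie on distinct two-coloured lines through $\sigma$. Two walls share at most one square, so the same holds in the same tree for every $\sigma\in\mathcal S$.

Any three squares of $\mathcal S$ therefore determine three distinct lines. These meet pairwise, so they have a common vertex. Two of the lines meet in exactly one of the three edges, so this vertex lies on all three. Hence all the edges share a vertex, which corresponds to an edge of $\Sigma$.
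\end{proof}

\begin{lemma}\label{lem:faithful}
A homeomorphism $h$ of $Z$ which acts trivially on $\check H^1(Z;\F)$ is the identity.
\end{lemma}

\begin{proof}
Otherwise some open set is disjoint from its image. It contains a circle $O$, namely a translate of the limit set of an induced cycle of $\G$. Since $\dim Z=1$, the restriction from $\check H^1(Z;\F)$ to $\check H^1(O\sqcup hO;\F)$ is onto. A class which is nonzero on $O$ and zero on $hO$ is moved by $h$.
\end{proof}

\subsection{Straightened squares}\label{sec:straight}
Make each square of $\Sigma$ a regular hyperbolic square with angles $\theta=2\pi/g$. Its area is $2\pi-4\theta$. Then $\Sigma$ is CAT($-1$), and walls and their sides are convex.

Let $\Sigma'=\Sigma_{\G'}$, and let $f$ be a quasi-isometry from the vertices of $\Sigma'$ to those of $\Sigma$. Extend $f$ over the edges by geodesics, and then over the squares by fillings of bounded diameter. For a square $\sigma'$, the quadrilateral $f(\partial\sigma')$ bounds a unique mod $2$ two-chain. Let $\Phi(\sigma')$ be its support, which we consider up to sets of area zero.

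By Reshetnyak's theorem \cite{Resh}, a geodesic quadrilateral in a CAT($-1$) space bounds a $1$-Lipschitz image of a convex hyperbolic quadrilateral. Hence $\area\Phi(\sigma')\le2\pi$. Also, for almost every point $y$ of a square $\sigma$, computing local degrees gives
\begin{equation}\label{eq:degree}
f^*[\sigma]=\sum_{\sigma':\,y\in\Phi(\sigma')}[\sigma'].
\end{equation}

Call $\sigma'$ and $\sigma$ \emph{partners} if $f^*[\sigma]=[\sigma']$. This depends only on the boundary map of $f$. By Lemma~\ref{lem:class}, a square has at most one partner. We say that $\sigma'$ is:
\begin{itemize}
\item \emph{good} if it has a partner $\sigma$ and $\area(\sigma\setminus\Phi(\sigma'))<c_0$;
\item \emph{exact} if it has a partner $\sigma$ and $f$ maps $\partial\sigma'$ isomorphically onto $\partial\sigma$.
\end{itemize}
Here $c_0$ is the absolute constant in the next lemma. Exact squares are good.

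\begin{lemma}\label{lem:corner}
There is an absolute constant $c_0>0$ such that the following holds for large $g$. Each good square $\sigma'$ comes with a natural isomorphism $\iota_{\sigma'}$ onto its partner. If all $d$ squares containing an edge $e'$ are good, then their isomorphisms agree on $e'$.
\end{lemma}

\begin{proof}
Parametrise each edge $e$ of $\Sigma$ by arclength from its midpoint. As $g\to\infty$, the squares converge to the regular ideal square. So for large $g$, a neighbourhood of $e[-7,7]$ of definite width contains no vertex and consists of $d$ hyperbolic half-strips. Say that a geodesic \emph{follows} $e$ if a subsegment, parametrised by arclength, stays $\delta_1$-close to $e|_{[-2,2]}$. For a small absolute $\delta_1$ we have:

\begin{quote}
$(*)$ Suppose a geodesic follows an edge $e$ of $\sigma$. Then its endpoints lie on opposite sides of the wall dual to $e$. It stays on the same side as $e$ of the other wall $H'$ of $\sigma$, at distance more than $1/2$ from $H'$.
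\end{quote}

The first claim holds because the sides of a wall are convex. For the second, the distance from $e(t)$ to $H'$ is close to $\operatorname{arcsinh}(\cosh t)$. The distance to $H'$ is convex along the geodesic, so it attains its minimum on the subsegment.

Choose $\delta_2$ so small that a geodesic between vertices follows $e$ whenever it passes within $\delta_2$ of two points of $e[-5,5]$ at least $1$ apart. This is possible because such a geodesic runs in two of the half-strips, where it is a hyperbolic line. Put $c_0=\delta_2/4$, and take $g$ so large that $4\theta<c_0$.

Let $\sigma'$ be good with partner $\sigma$. The symmetric difference of $\Phi(\sigma')$ and $\sigma$ has area less than $2c_0+4\theta<\delta_2$. Let $e$ be an edge of $\sigma$, and consider the $d$ segments of length $\delta_2$ perpendicular to $e$ at $e(t)$. If they all miss $f(\partial\sigma')$, then an even number of them lie in $\Phi(\sigma')$ and the others miss it. One of them then lies in the symmetric difference. So each unit interval in $[-5,5]$ contains some $t$ for which $f(\partial\sigma')$ comes within $\delta_2$ of $e(t)$. Using five such intervals at mutual distance at least $1$, we find a side of the quadrilateral which follows $e$.

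By $(*)$, no side follows two edges of $\sigma$, and sides following opposite edges are disjoint. So we have a bijection between sides and edges which preserves adjacency. This defines $\iota_{\sigma'}$. It sends a vertex $x$ to the corner of $\sigma$ lying on the same side as $f(x)$ of both walls of $\sigma$.

Now suppose the squares $\sigma'_1,\dots,\sigma'_d$ containing $e'$ are good. Their classes sum to zero. So by Lemma~\ref{lem:class}, their partners $\sigma_i$ share an edge $e$. Let $H$ be the wall dual to $e$, and let $H_i$ be the other wall of $\sigma_i$. The sides of the $H_i$ away from $e$ are pairwise disjoint. The geodesic $f(e')$ follows an edge $e_i$ of each $\sigma_i$.

By $(*)$, $e_i$ is dual to $H$ if and only if $f(e')$ crosses $H$. If it does not cross $H$, then it has an endpoint beyond each $H_i$, which is impossible. So each $e_i$ is $e$ or the edge opposite $e$. If $e_1$ were opposite $e$, then $f(e')$ would stay more than $1/2$ beyond $H_1$, and so could not follow $e_2$. Hence $e_i=e$ for all $i$. Each $\iota_{\sigma'_i}$ sends an endpoint $x$ of $e'$ to the endpoint of $e$ on the same side of $H$ as $f(x)$.
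\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:average}
Put $W'=W_{\G'}$. The given quasi-isometry induces a quasisymmetric homeomorphism, which we use to identify $\partial W'$ with $Z$. Let $G$ be the group of quasisymmetric homeomorphisms of $Z$, with the uniform topology. By Theorem~\ref{thm:uniform} and the Arzel\`a--Ascoli theorem, $G$ is locally compact and acts properly on the space of distinct triples in $Z$. The groups $W$ and $W'$ act faithfully, properly and cocompactly on this space. So they are uniform lattices in $G$, and $G$ is unimodular. Fix a Haar measure.

A \emph{selector} is a Borel map $\phi:G\to W$ such that $\phi(wh)=w\phi(h)$ for $w\in W$, and such that the elements $\phi(h)^{-1}h$ lie in a compact set. Selectors exist because $W$ is a uniform lattice. For $h\in G$, define $f_h:W'\to W$ by $f_h(x)=\phi(hx)$. This is a quasi-isometry with boundary map $h$, and its constants do not depend on $h$. We have $f_{whw'}(x)=wf_h(w'x)$.

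For equivariant nonnegative functions $F'(h,\sigma')$ and $F(h,\sigma)$, on squares of $\Sigma'$ and $\Sigma$ respectively, define \emph{densities}
\[\langle F'\rangle'=\int_{W\backslash G}\sum_{\sigma'\ni1}F'(h,\sigma')\,dh,\qquad
\langle F\rangle=\int_{G/W'}\sum_{\sigma\ni1}F(h,\sigma)\,dh.\]
If $T(h,\sigma',\sigma)\ge0$ satisfies $T(whw',\sigma',w\sigma)=T(h,w'\sigma',\sigma)$, then
\begin{equation}\label{eq:MT}
\Big\langle\sum_\sigma T\Big\rangle'=\frac14\int_G\sum_{\sigma'\ni1}\sum_{\sigma\ni1}T\,dh=\Big\langle\sum_{\sigma'}T\Big\rangle.
\end{equation}
Interchanging $\G$ and $\G'$ interchanges $\langle1\rangle'$ and $\langle1\rangle$. So we may assume that $\langle1\rangle'\le\langle1\rangle$.

For a selector $\phi$, let $\mathcal N(\phi)$ be the density of the squares of $\Sigma'$ which are not exact for $f_h$. Let $\mathcal B(\phi)$ be the density of those which are not good.

\begin{lemma}\label{lem:area}
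$c_0\mathcal B(\phi)\le4\theta\mathcal N(\phi)$.
\end{lemma}

\begin{proof}
Let $U$ be the set of squares of $\Sigma$ which are not partners of exact squares. Let $U_0\subset U$ consist of those which are not partners of good squares. Applying \eqref{eq:MT} to the partner relation shows that $U$ and $U_0$ have densities at least $\mathcal N$ and $\mathcal B$ respectively.

Let $\sigma\in U$. By \eqref{eq:degree}, almost every $y\in\sigma$ lies in some $\Phi(\sigma')$, and no such $\sigma'$ is exact. If there is only one such $\sigma'$, then it is the partner of $\sigma$. So if $\sigma\in U_0$, a subset of $\sigma$ of area at least $c_0$ is covered at least twice.

Apply \eqref{eq:MT} to the function which is $\area(\Phi(\sigma')\cap\sigma)$ for inexact $\sigma'$, and $0$ otherwise. This gives
\[(2\pi-4\theta)\mathcal N+c_0\mathcal B\le2\pi\mathcal N.\qedhere\]
\end{proof}

\begin{lemma}\label{lem:repair}
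For each selector $\phi$ there is a selector $\phi_1$ with $\mathcal N(\phi_1)\le K\mathcal B(\phi)$.
\end{lemma}

\begin{proof}
Fix $h$ and a vertex $x$ of $\Sigma'$. Suppose exactly $m$ squares at $x$ are not good. Identify the link of $x$ with $\G'$, and call a vertex of the link good if its $d$ squares are good. At most $2m$ vertices are not good. By Lemma~\ref{lem:corner}, each good vertex has a well-defined label $\iota_{\sigma'}(x)\in W$, and adjacent good vertices have the same label.

Divide the good vertices into classes according to their labels. In total at most $2dm$ edges leave these classes. Apart from one largest class, each contains at most half the vertices of $\G'$. So by expansion, the other classes contain at most $2dm/\eps$ vertices altogether.

Let $f_{1,h}(x)$ be the label of a largest class, breaking ties by a fixed ordering of the vertices of $\G'$. If there is no good vertex, put $f_{1,h}(x)=f_h(x)$. Then all but $Km$ of the squares at $x$ are good and satisfy $\iota_{\sigma'}(x)=f_{1,h}(x)$.

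The construction is Borel and equivariant. It moves each vertex a bounded distance, because $\Phi(\sigma')$ meets the partner of a good square $\sigma'$. So it comes from the selector $\phi_1(h)=f_{1,h}(1)$. A good square with $\iota_{\sigma'}=f_{1,h}$ at all four corners is exact for $f_{1,h}$. Integrating over $h$, and using the invariance of Haar measure under $W'$, gives the lemma.
\end{proof}

Since $\theta=2\pi/g$, for large $g$ these two lemmas give $\mathcal N(\phi_1)\le\mathcal N(\phi)/2$. Iterating, we obtain selectors $\phi_i$ with $\sum_i\mathcal N(\phi_i)<\infty$. By the Borel--Cantelli lemma, for almost every $h$, each square of $\Sigma'$ is exact for $f_{i,h}$ for all large $i$.

Fix such an $h$. Partners do not depend on $i$, so $f_{i,h}(x)$ takes only finitely many values for each $x$. A subsequence therefore converges pointwise to a cellular map $\psi:\Sigma'\to\Sigma$, which sends each square isomorphically onto its partner. In particular $\psi$ is injective on squares. So on each link it induces a map between connected $d$-regular graphs which is injective on edges. Such a map is an isomorphism. Hence $\psi$ is a covering map, and so it is an isomorphism. Its boundary map agrees with $h$ on the classes of squares, so it equals $h$ by Lemma~\ref{lem:faithful}.

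Thus almost every $h\in G$ is induced by an isomorphism $\Sigma'\to\Sigma$. Applying this to the identity map of $W$ shows that the image of $\Aut(\Sigma)$ in $G$ has full measure. Being a subgroup, it is all of $G$. Returning to general $\G'$, we may compose $\psi$ with the automorphism inducing $h^{-1}$. We obtain an isomorphism with the same boundary map as the given quasi-isometry, and so at bounded distance from it. It is unique by Lemma~\ref{lem:class}.\qed

\section{Applications}\label{sec:app}

We finish by deducing the two corollaries stated in the introduction.

\begin{proof}[Proof of Corollary~\ref{cor:class}]
Parts (1) and (2) follow from Theorem~\ref{thm:main}, since the vertex links of $\Sigma_\G$ are copies of $\G$.

For (3), a finitely generated group $G_1$ quasi-isometric to $W$ has a proper cobounded quasi-action on $\Sigma$. By Theorem~\ref{thm:main}, each element is at bounded distance from a unique automorphism. Since $\Sigma$ is hyperbolic, the bound depends only on the quasi-isometry constants. So $G_1$ acts geometrically on $\Sigma$.

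By Agol's theorem \cite{Agol}, a hyperbolic group acting geometrically on a CAT(0) cube complex is virtually special. So $G_1$ has a torsion-free subgroup of finite index, and its quasiconvex subgroups are separable \cite{HW}. This subgroup is a uniform lattice in $\Aut(\Sigma)$. Shepherd \cite{Shep} proved that a uniform lattice in the automorphism group of the right-angled building of a graph product of finite groups is commensurable with a conjugate of the graph product, provided that its convex subgroups are separable. Applying this to $W$ completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:generic}]
Consider a uniformly random $d$-regular graph on $n$ vertices. With probability tending to $1$, its Cheeger constant is bounded below in terms of $d$ \cite{Bol88} and it has no nontrivial automorphism \cite{Bol82}. Moreover there is $\eps>0$ such that, with probability tending to $1$, all sets with $|S|\le\eps n$ have $|\partial S|\ge(d-\frac52)|S|$ \cite[Theorem 4.16]{HLW}. So conditions (2) and (3) of Standing Assumptions~\ref{SA} hold for some $\eps=\eps(d)$.

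Let $g=g(d,\eps)$. The probability of having girth at least $g$ tends to a positive limit \cite[Section 2.4]{Bol}. So the same statements hold after conditioning on the girth.

If $\Aut(\G)$ is trivial, then every automorphism of $\Sigma$ preserves the types of edges, and so $\Aut(\Sigma)=W$. The result now follows from Corollary~\ref{cor:class}.
\end{proof}

\end{document}
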